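# Finiteness and uniform boundedness of multiplicities for p-adic spherical pairs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $H$ be a spherical subgroup of a reductive group $G$ over a $p$-adic field $F$. We prove that $\dim\operatorname{Hom}_{H(F)}(\pi,\chi)$ is bounded independently of the irreducible smooth representation $\pi$ and the character $\chi$, with no restriction on $p$, $G$ or $H$. We also prove that an algebraic subgroup has finite multiplicities exactly when it has an open orbit on the variety of minimal parabolic subgroups. These results settle the finite multiplicity conjecture for $p$-adic spherical varieties and a conjecture of Aizenbud, Gourevitch and Minchenko.

## 1. Introduction

Let $F$ be a finite extension of $\mathbb Q_p$, with algebraic closure $F^a$. Let $G$ be a connected reductive $F$-group, $P_0$ a minimal parabolic $F$-subgroup, and $H$ an algebraic $F$-subgroup. Call $H$ *spherical* if it has an open orbit on the flag variety of $G_{F^a}$, and *$F$-spherical* if it has an open orbit on $G/P_0$. For an irreducible smooth complex representation $\pi$ of $G(F)$ and a smooth character $\chi$ of $H(F)$, put
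$$m(\pi,\chi)=\dim\operatorname{Hom}_{H(F)}(\pi,\chi).$$

**Previous results.** Over $\mathbb R$, multiplicities are finite for $\mathbb R$-spherical subgroups and uniformly bounded for spherical ones. This is due to Kobayashi and Oshima [KO]; see also [KS]. Aizenbud, Gourevitch and Minchenko [AGM] reproved the uniform bound using holonomicity of relative characters, and conjectured a $p$-adic analogue.

Over $p$-adic fields, even finiteness has been conjectural for general spherical subgroups (see [AS]). Apart from multiplicity one theorems for particular pairs, the main results are these.

* Delorme [De] proved finiteness for symmetric pairs.
* Sakellaridis and Venkatesh [SV, Theorem 5.1.5] proved finiteness for wavefront spherical varieties of split groups.
* Dagan [Da] proved a uniform bound for symmetric pairs when $p$ is large relative to the rank.

**New results.**

**Theorem A.** *If $H$ is spherical, there is a constant $C=C(F,G,H)$ such that $m(\pi,\chi)\le C$ for all $\pi$ and $\chi$.*

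**Theorem B.** *All the multiplicities $m(\pi,\chi)$ are finite if and only if $H$ is $F$-spherical.*

**Theorem C** (the conjecture of [AGM])**.** *Let $H_1,H_2\subset G$ be spherical. Consider the distributions on $G(F)$ that are left $(H_1(F),\chi_1)$-equivariant, right $(H_2(F),\chi_2)$-equivariant, and eigen for a given character of the Bernstein centre. They form a finite-dimensional space, whose dimension is bounded independently of all three characters.*

By Frobenius reciprocity, Theorem A bounds $\dim\operatorname{Hom}_{G(F)}(C_c^\infty(X(F)),\pi)$ for every spherical variety $X$. Theorem B verifies the hypothesis of the finite generation criterion of [AAG] and [AGS, Appendix B]. Hence $(\operatorname{ind}_{H(F)}^{G(F)}\chi)^K$ is finitely generated over the Hecke algebra for every spherical $H$ and compact open $K$. Likewise, the finiteness of homological multiplicities in [AS] now holds for all spherical pairs.

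Our constants are ineffective. We do not address uniformity in $F$, which is studied in [AA] and [Da].

**Method.** We reduce to supercuspidal representations and take the ultraproduct $\pi$ of a sequence of them. In §3 we attach to $\pi$ a coarse infinitesimal character $\lambda$, with centralizer $M$. Near $\lambda$, the group $G$ contracts to a group $\bar G=M\ltimes\mathfrak n$, and each point of $G/H$ yields a limit subgroup of $\bar G$. In §4 we show that a point contributes nothing to the multiplicity if its limit has an extra split symmetry. In §§5–6 we show that this happens outside countably many orbits. Saturation then turns "countable" into "finite".

The proof draws on Howe's Kirillov theory [Ho], Bernstein's proof of uniform admissibility [B], and Knop's invariant collective motion [Kn]. Our compact subgroups resemble Yu's [Y], and our limits resemble the boundary degenerations of [SV]. No classification of supercuspidal representations or of spherical varieties is used.

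## 2. Preliminaries

### 2.1. Reduction to supercuspidal representations

**Theorem 2.1.** *Let $F=\mathbb Q_p$, let $G$ be semisimple and $H$ connected, and let $\Gamma\subset H(F)$ be open of finite index. Let $\pi$ range over irreducible supercuspidal representations and $\chi$ over smooth characters of $\Gamma$. Then $\dim\operatorname{Hom}_\Gamma(\pi,\chi)$ is*

*(a) bounded, if $H$ is spherical;*

*(b) finite, if $H$ is $F$-spherical.*

This implies Theorem A and the "if" part of Theorem B, as follows. By Weil restriction, assume $F=\mathbb Q_p$. If $H$ is $F$-spherical, then $P_0(F)\backslash G(F)/H(F)$ is finite [KZ]. The converse also holds, since one of finitely many double cosets must be open.

Every $\pi$ is a quotient of some $\operatorname{Ind}_P^G\sigma$, where $P\supset P_0$ and $\sigma$ is an irreducible supercuspidal representation of the Levi quotient $L$. Filter the induced representation by the finitely many double cosets $P(F)gH(F)$. Frobenius reciprocity bounds the contribution of each by $\dim\operatorname{Hom}_{H_g(F)}(\sigma,\chi')$. Here $H_g$ is the image of $P\cap gHg^{-1}$ in $L$, and $\chi'$ is a character. (The map onto $H_g$ has unipotent kernel, so it is surjective on $F$-points.) The orbits of $H_g$ on flag varieties of $L$ inject into those of $gHg^{-1}$ on flag varieties of $G$. Thus $H_g$ is again spherical, respectively $F$-spherical.

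We may therefore assume that $\pi$ is supercuspidal, and also that $H$ is connected. Let $Z$ be the connected centre and $G'$ the derived group. Put $H'=(HZ\cap G')^\circ$ and $\Gamma=H(F)Z(F)\cap H'(F)$. Then $H'\subset G'$ inherits the hypothesis on $H$, and $\Gamma$ is open of finite index in $H'(F)$. All $(H(F),\chi)$-equivariant functionals on $\pi$ are equivariant for one character of $\Gamma$. Finally, $\pi|_{G'(F)}$ is a sum of at most $[G(F):Z(F)G'(F)]$ irreducible supercuspidals. This completes the reduction.

### 2.2. Conventions and two lemmas

Through §6 we work in the setting of Theorem 2.1. Identify $\mathfrak g^*$ with $\mathfrak g$ by the Killing form, and write $g\xi$ for the adjoint action. Fix a character $\psi$ of $F$ with kernel $\mathbb Z_p$. For a lattice $Q$, let $Q^\perp$ be its dual lattice. Norms are sup norms in a basis. A *twisted Levi subgroup* is an $F$-subgroup that is a Levi subgroup over $F^a$.

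Fix a faithful matrix representation of $G$. Let $\mathfrak k_n\subset\mathfrak g$ consist of the matrices with entries in $p^n\mathbb Z_p$, and put $K_n=\exp\mathfrak k_n$ for $n\ge2$. If $Q\subset\mathfrak k_2$ is a lattice with $[Q,Q]\subset p^2Q$, then $\exp Q$ is a group and $\exp$ preserves Haar measure. The Campbell–Hausdorff series converges on $Q$ at a rate independent of $Q$, and
$$\log(e^Xe^Y)\in X+Y+p^{-1}[Q,Q].\tag{2.1}$$

**Lemma 2.2.** *There is $\varepsilon>0$ with the following property. For each $\chi$ there is $\nu\in(\mathfrak h/[\mathfrak h,\mathfrak h])^*$ such that*
$$\exp X\in\Gamma,\qquad \chi(\exp X)=\psi(\nu(X))$$
*whenever all eigenvalues of $X\in\mathfrak h$ have absolute value at most $\varepsilon$. One may add to $\nu$ any sufficiently small $F$-rational element of the span of the differentials of algebraic characters of $H_{F^a}$, where smallness is independent of $\chi$.*

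*Proof.* Take a Levi decomposition $H=R\ltimes H_u$. Write $X=X_1+X_2+X_3$ according to $\mathfrak h=\mathfrak h_u\oplus\mathfrak z(\mathfrak r)\oplus[\mathfrak r,\mathfrak r]$.

The divisible group $H_u(F)$ lies in $\Gamma$. On it, $\chi=\psi\circ\nu_1\circ\log$ for a unique linear form $\nu_1$. This form is $\Gamma$-invariant, so it kills $[\mathfrak h,\mathfrak h_u]$. Modulo $\exp[\mathfrak h,\mathfrak h_u]$ we have $e^X=e^{X_1}e^{X_2}e^{X_3}$.

The eigenvalues of $X_2$ and $X_3$ are $O(\varepsilon)$. So $X_2$ lies in a fixed small lattice, on which $\chi\circ\exp=\psi\circ\nu_2$ for some linear $\nu_2$. The commutator subgroup of $\Gamma\cap[R,R](F)$ has some finite index $e$ in the semisimple $p$-adic group $[R,R](F)$. For small $\varepsilon$ it contains $e^{X_3}=\exp(X_3/e!)^{e!}$. Take $\nu=\nu_1+\nu_2$. The last assertion holds because differentials of algebraic characters depend only on $X_2$. ∎

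Let $M$ be a connected reductive $F$-group and $A$ a maximal split torus. Let $K_M$ be the parahoric subgroup of a special vertex in the apartment of $A$. A lattice in an algebraic representation of $M$ is *good* if it is $K_M$-stable and graded by the weights of $A$. Good lattices exist: take a lattice stable under the Bruhat–Tits group scheme.

Let $W$ be an algebraic representation of $M$. Call $(\zeta,v)\in\mathfrak m\times W$ *unstable* if every $M$-invariant polynomial that is homogeneous of positive degree in $v$ vanishes there.

**Lemma 2.3.** *Let $\mathcal B\subset\mathfrak m$ be a good lattice. There is a finite set $E\subset M(F)$ with the following property. For every $n$ and every unstable $F$-point $(\zeta,v)$ with $\zeta\in p^{-n}\mathcal B$, some $m\in E$ satisfies*
$$m\zeta\in p^{-n}\mathcal B,\qquad \|mv\|\le\tfrac12\|v\|.$$

*Proof.* By scaling, assume $n=0$ and $\|v\|=1$. These points form a compact set and the conclusion is an open condition. So it suffices to treat one point.

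The points $(\zeta,v)$ and $(\zeta,0)$ have the same invariants, so the orbit closure of $(\zeta,v)$ meets $\mathfrak m\times0$. By Kempf's theorem [Ke, Corollary 4.3], there is an $F$-cocharacter $b$ for which $\zeta$ has weights $\ge0$ and $v$ has weights $>0$. These conditions persist when $b$ is conjugated by its associated parabolic subgroup. By the Iwasawa decomposition, we may thus take $b$ in a $K_M$-conjugate of $A$. Then $m=b(p^j)$ works for large $j$. ∎

### 2.3. The local structure theorem

We use the following theorem, from [BLV] for $k=F^a$ and from [KK, §4] for $k=F$.

> **(LS)** Let $P_{\min}$ be a minimal parabolic $k$-subgroup with $P_{\min}H$ open in $G$. Let $P$ be the left stabilizer of $P_{\min}H$, with unipotent radical $U$. The complement of $PH$ is the zero set of a $P\times H$-eigenfunction $f\in k[G]$ with $f(1)=1$. The centralizer $L$ of $\kappa=df_1\in\mathfrak g$ is a Levi subgroup of $P$. The group $L_0=P\cap H$ lies in $L$ and contains all $k$-isotropic simple factors of $L$.

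Note that $\kappa|_{\mathfrak h}$ is the differential of a character of $H$.

### 2.4. Ultraproducts

Fix a nonprincipal ultrafilter on $\mathbb N$. An *internal* object is the ultraproduct of a sequence of ordinary objects. It is *standard* if the sequence is constant. We use Łoś's theorem freely. We also use *saturation*: an internal set covered by countably many internal sets is covered by finitely many of them. The words "finite" and "countable" keep their ordinary meaning.

Let $\mathbb F$ and ${}^*\mathbb C$ be the ultrapowers of $F$ and $\mathbb C$. Let $\mathcal O\subset\mathbb F$ be the ring of *bounded* elements, those with absolute value below some real number. Let $\mathfrak o$ be the ideal of infinitesimal elements. Then $\mathcal O$ is a henselian valuation ring, with residue map $\operatorname{st}:\mathcal O\to F$. In particular, its residue characteristic is zero.

Hensel's lemma over $F$ gives the following.

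> **(H)** Suppose a system of internal power series on a standard ball differs from a system of standard polynomials by series of infinitesimal Gauss norm. Then each $F$-rational zero at which the polynomial system is submersive is the standard part of a zero of the internal system.

Let $(\pi,V)$, $\chi$, $\nu$ be the ultraproducts of sequences $\pi_i,\chi_i,\nu_i$ as in Theorem 2.1 and Lemma 2.2. For part (a) the sequences are arbitrary, and for part (b) they are constant. It suffices to prove that **the internal space $\operatorname{Hom}_\Gamma(\pi,\chi)$ has finite dimension over ${}^*\mathbb C$.**

## 3. The contraction attached to $\pi$

### 3.1. A coarse infinitesimal character

Kirillov's character formula for uniform pro-$p$ groups [Ho, J, BS] implies the following, also for $p=2$.

> **(K)** For a finite-dimensional smooth representation of $K_n$, the function $X\mapsto\operatorname{tr}(\exp X)$ on $\mathfrak k_{n+1}$ is a nonnegative linear combination of characters $\psi(\langle\xi,\cdot\rangle)$.

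For an ordinary smooth representation $\sigma\neq0$ of $G(F)$, let $\operatorname{Sp}(\sigma)\subset\mathfrak g$ be the set of $\xi$ that occur in this way for some finite-dimensional $K_2$-subrepresentation. This set is $K_2$-stable.

Fix a basis of $\mathfrak g$. Let $d(\xi)$ be the largest absolute value of a minor of $\operatorname{ad}\xi$, including the empty minor $1$. Let $d_0(\xi)=\prod\max(1,|a|)$, where $a$ runs over the eigenvalues of $\operatorname{ad}\xi$.

**Lemma 3.1.** *There is a constant $C$, independent of $\sigma$, such that some $\xi\in\operatorname{Sp}(\sigma)$ satisfies $d(\xi)\le Cd_0(\xi)$.*

*Proof.* Given $g\in G(F)$, choose $n$ with $\mathfrak k_n\subset\mathfrak k_3\cap g\mathfrak k_3$. If $V_1$ is a finite-dimensional $K_2$-subrepresentation, then $gV_1$ is a $K_n$-direct summand of its $K_2$-span. Applying (K) to a complement gives
$$g\operatorname{Sp}(\sigma)\subset\operatorname{Sp}(\sigma)+\mathfrak k_{n+1}^\perp.\tag{3.1}$$

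Put $W=\operatorname{End}(\bigwedge\mathfrak g)$ and $v(\xi)=\bigwedge\operatorname{ad}\xi$, so that $d(\xi)=\|v(\xi)\|$. Take $E$ from Lemma 2.3 with $M=G$. The unit vectors $v$ with $\|gv\|>\frac12$ for all $g\in E$ form a compact set disjoint from the null cone. Evaluating homogeneous invariants gives $c>0$ such that $\|gv\|\ge c$ for all these $v$ and all $g\in G(F^a)$.

Choose $n$ so that (3.1) holds for all $g\in E$. Choose $s$ so that $\operatorname{ad}(p^s\mathfrak k_{n+1}^\perp)$ consists of integral matrices. Let $\xi\in\operatorname{Sp}(\sigma)$ minimize $d(p^s\xi)\in p^{\mathbb N}$. Adding an integral matrix does not change the largest absolute value of a minor. So (3.1) gives $d(p^sg\xi)\ge d(p^s\xi)$ for $g\in E$. Therefore
$$c\,d(p^s\xi)\le\inf_{g\in G(F^a)}d(p^sg\xi)\le C'd_0(p^s\xi).$$
The last inequality holds because every orbit closure meets a fixed Cartan subalgebra. Removing $p^s$ changes both sides by bounded factors. ∎

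**Lemma 3.2.** *There are a standard twisted Levi subgroup $M$ and an element $\lambda\in\mathfrak z(\mathfrak m)(\mathbb F)$ with these properties: all eigenvalues of $\operatorname{ad}\lambda$ on $\mathfrak n=\mathfrak m^\perp$ are unbounded, and $\operatorname{Sp}(\pi)$ meets $\lambda+\mathfrak m(\mathcal O)$.*

*Proof.* Take an internal $\xi$ as in Lemma 3.1. Choose $s\in\mathbb Z_p$ not infinitesimally close to an eigenvalue of $\operatorname{ad}\xi$. Then $|\det(s-\operatorname{ad}\xi)|$ is comparable to $d_0(\xi)$. By Cramer's rule, $R=(s-\operatorname{ad}\xi)^{-1}$ is a bounded matrix.

Since $\mathcal O$ is henselian, $\mathfrak g(\mathcal O)$ splits into a summand on which $R$ is invertible and one on which $R$ is nilpotent modulo $\mathfrak o$. The first spans the sum $\mathfrak m_1$ of the generalized eigenspaces of $\operatorname{ad}\xi$ with bounded eigenvalues. This is a twisted Levi subalgebra containing $\xi$. Both the orthogonal projector onto $\mathfrak m_1$ and $\operatorname{ad}\xi|_{\mathfrak m_1}=s-R^{-1}$ are bounded.

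The orthogonal projectors onto Levi subalgebras form finitely many $G$-orbits. These orbits are closed, because the stabilizers contain maximal tori. So the standard part of our projector is the projector onto a standard twisted Levi subalgebra $\mathfrak m$. Orbit maps are open, so after conjugating $\xi$ by ${}^*K_2$ we have $\mathfrak m_1=\mathfrak m(\mathbb F)$. Let $\lambda$ be the central component of $\xi$. ∎

Fix $M$ and $\lambda$. For Theorem 2.1(b), where $\pi$ is standard, we take $M=G$ and $\lambda=0$.

### 3.2. The contracted group

Write $\mathfrak n=\bigoplus\mathfrak n_j$, grouping the weights $\alpha$ of $\mathfrak z(\mathfrak m)$ into orbits under Galois conjugation and sign. On each $\mathfrak n_j$ the absolute value $|\alpha(\lambda)|$ is constant. Choose $\epsilon_j\in\mathfrak o$ such that $\epsilon_j^2\alpha(\lambda)$ is bounded and not infinitesimal. Let $\delta$ be the operator equal to $1$ on $\mathfrak m$ and to $\epsilon_j$ on $\mathfrak n_j$. It is self-adjoint and commutes with $M$. Put
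$$\mathfrak J=\delta\mathfrak g(\mathcal O),\qquad \mathfrak J^\vee=\delta^{-1}\mathfrak g(\mathcal O),\qquad \mathfrak D=\lambda+\mathfrak J^\vee.$$
For $X\in\mathfrak J$ and $\xi\in\mathfrak D$, define the *reductions*
$$\bar X=\operatorname{st}(\delta^{-1}X),\qquad \bar\xi=\operatorname{st}(\delta(\xi-\lambda)).$$

Suppose $[\mathfrak n_i,\mathfrak n_j]$ has a component in $\mathfrak n_k$. The ultrametric inequality bounds $|\epsilon_i\epsilon_j/\epsilon_k|$ by a standard multiple of $\max(|\epsilon_i|,|\epsilon_j|)$, so it is infinitesimal. Hence $\mathfrak J$ is a Lie algebra. Its reduction is the Lie algebra $\bar{\mathfrak g}$ of
$$\bar G=M\ltimes\mathfrak n,$$
where $\mathfrak n$ is now abelian. We regard $\bar\xi$ as an element of $\bar{\mathfrak g}^*$.

The formula $\omega(u,u')=\operatorname{st}\langle\lambda,[\delta u,\delta u']\rangle$ defines an $M$-invariant symplectic form on $\mathfrak n$. Extend it by zero on $\mathfrak m$. For $X,Y\in\mathfrak J$ and $\xi\in\mathfrak D$,
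$$\operatorname{st}\langle\xi,[X,Y]\rangle=\beta_{\bar\xi}(\bar X,\bar Y),\qquad\text{where }\ \beta_\eta=\langle\eta,[\cdot,\cdot]\rangle+\omega .$$
Thus $[\mathfrak J,\mathfrak D]\subset\mathfrak J^\vee$. The reduced infinitesimal action integrates to an affine action $*$ of $\bar G$ on $\bar{\mathfrak g}^*$. Here $M$ acts linearly, and for $u\in\mathfrak n$, $\zeta\in\mathfrak m$,
$$u*\zeta=\zeta+\omega(\cdot,u)+q(u),$$
with $q:\mathfrak n\to\mathfrak m$ quadratic. So $(u,\zeta)\mapsto u*\zeta$ is an isomorphism of varieties $\mathfrak n\times\mathfrak m\to\bar{\mathfrak g}^*$. Put $\mu(u*\zeta)=\zeta$. The stabilizer algebra $\bar{\mathfrak g}_\eta$ is the radical of $\beta_\eta$, and it is conjugate to $\mathfrak m_{\mu(\eta)}$.

Fix a good lattice $\mathcal B\subset\mathfrak m$, with dual $\mathcal L$. For a standard lattice $\Lambda\subset\mathfrak n$, put
$$\mathcal Q(n,\Lambda)=p^n\mathcal L\oplus\Lambda\subset\bar{\mathfrak g}.$$
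Its preimage $Q(n,\Lambda)\subset\mathfrak J$ is an internal lattice. **From now on, $n$ is a standard integer, sufficiently large in terms of the other standard data.** Then $Q=Q(n,\Lambda)$ satisfies $[Q,Q]\subset p^2Q$, and the Campbell–Hausdorff series on $Q$ commutes with reduction.

Let $\mathfrak J^+\subset\mathfrak J$ be the preimage of $\mathfrak n$. It follows that $\exp\mathfrak J^+$ is a group, and that
$$\mathcal J=M(F)\ltimes\exp\mathfrak J^+\subset G(\mathbb F)$$
has a surjective homomorphism $g\mapsto\bar g$ onto $\bar G(F)$. Its kernel is $\exp(\mathfrak o\mathfrak J)$, and it sends $\exp X$ to $\exp\bar X$ for $X\in Q$. The group $\mathcal J$ contains $M(\mathcal O)$, and it contains $\exp Q$ with countable index.

In the coordinate $\delta(\xi-\lambda)$ on $\mathfrak D$, elements of $\operatorname{ad}\mathfrak J^+$ act by bounded affine matrices, and any product of three of them is infinitesimal. Hence $\mathcal J$ preserves $\mathfrak D$, and $\overline{g\xi}=\bar g*\bar\xi$. For the same reason, on each standard ball the series
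$$\Psi(u,\zeta)=\delta\big(\exp(\delta u)(\lambda+\zeta)-\lambda\big)$$
differs infinitesimally from $u*\zeta$. By (H), every $\xi\in\mathfrak D$ has the form
$$\xi=\exp(\delta u)(\lambda+\zeta),\qquad u\in\mathfrak n(\mathcal O),\quad \zeta\in\mathfrak m(\mathcal O),\quad \bar\xi=\operatorname{st}(u)*\operatorname{st}(\zeta).\tag{3.2}$$

### 3.3. Vectors localized near $\lambda$

Let $\mathcal Q\subset\bar{\mathfrak g}$ be a lattice on whose preimage $\exp$ converges, and let $\eta\in\bar{\mathfrak g}^*(F)$. Let $V(\mathcal Q;\eta)$ be the space of $w\in V$ such that
$$\pi(\exp X)w=\psi(\langle\lambda,X\rangle+\langle\eta,\bar X\rangle)\,w\qquad\text{whenever }\bar X\in\mathcal Q .$$
It depends on $\eta$ only modulo $\mathcal Q^\perp$. For $g\in\mathcal J$ we have $gV(\mathcal Q;\eta)=V(\bar g\mathcal Q;\bar g*\eta)$. So the union $V_\infty$ of these spaces is $\mathcal J$-stable.

Write $V(n,\Lambda;\eta)$ for $V(\mathcal Q(n,\Lambda);\eta)$, and omit $\eta$ when it is $0$. We henceforth take $\Lambda$ small enough that $\omega(\Lambda,\Lambda)\subset p\mathbb Z_p$. By (2.1), $\psi_\lambda(\exp X)=\psi(\langle\lambda,X\rangle)$ is then a character of $\exp Q(n,\Lambda)$. The spaces $V(n,\Lambda)$ exhaust $V_\infty$.

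Let $\Lambda^\vee$ be the $\omega$-dual of $\Lambda$. For fixed $k\ge0$ and $\Lambda_1\subset\Lambda$, and large $n$, we have
$$\mathcal Q(n,\Lambda)^\perp=\Lambda^\vee*p^{-n}\mathcal B,\tag{3.3}$$
$$V(n,\Lambda)=\sum_{\zeta\in p^{-n}\mathcal B}V(n-k,\Lambda;\zeta),\tag{3.4}$$
$$V(n,\Lambda_1)=\sum_{u\in\Lambda_1^\vee}\exp(\delta u)V(n,\Lambda).\tag{3.5}$$
The first follows from the formula for $u*\zeta$. Each of the others involves lattices $Q\subset Q'$ with $[Q',Q']\subset pQ$. By (2.1), $\exp Q'/\exp Q$ is the finite abelian group $Q'/Q$. Twist by $\psi_\lambda^{-1}$ and decompose under this group. For (3.5), also use $\exp(\delta u)V(n,\Lambda)=V(n,\Lambda;\omega(\cdot,u))$.

Since $G$ is semisimple and $\pi$ is supercuspidal, $V$ has an invariant internal inner product $(\cdot,\cdot)$.

**Proposition 3.3.** *The space $V_\infty$ is nonzero. Each $V(n,\Lambda)$ is finite-dimensional, and its matrix coefficients are supported on finitely many cosets $g\exp Q(n,\Lambda)$ with $g\in\mathcal J$.*

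*Proof.* Put $Q=Q(n,\Lambda)$ and $J=\exp Q$. Take $\xi\in\operatorname{Sp}(\pi)\cap(\lambda+\mathfrak m(\mathcal O))$. For large $n$, the elements $\xi$ and $\lambda$ define the same character of $Q$. By (K), for a suitable $K_2$-subrepresentation the average of $\operatorname{tr}(\exp X)\psi(-\langle\lambda,X\rangle)$ over $Q$ is positive. So $V(n,\Lambda)\ne0$.

For the other assertions we may shrink $Q$, so assume that $\Lambda$ is good. Let $e$ be the orthogonal projector onto $V(n,\Lambda)$. Let $\mathcal K\subset\mathcal J$ be the preimage of $K_M\ltimes\Lambda^\vee$. It commutes with $e$ and contains $J$ with finite index.

*Step 1: if $ege\ne0$, then $g\in\mathcal K M(\mathbb F)\mathcal K$.* The characters defined by $\lambda$ and $g\lambda$ agree on $Q\cap gQ$. So $g(\lambda+Q^\perp)$ meets $\lambda+Q^\perp$. By (3.2) and (3.3), after multiplying $g$ on both sides by $\mathcal K$ we have $g(\lambda+\zeta_1)=\lambda+\zeta_2$ with $\zeta_i\in\mathfrak m(\mathcal O)$.

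Take semisimple parts, and conjugate them by $M(\mathbb F^a)$ into a standard Cartan subalgebra of $\mathfrak m$. Their centralizers in $G$ lie in $M$. Hence $g\in MwM$ for a Weyl element $w$ with $w\lambda-\lambda$ bounded.

Choose a $\mathbb Q$-linear map $\mathbb F^a\to\mathbb Q$ that kills bounded elements and is nonzero on $\alpha(\lambda)$ for every root $\alpha$ outside $M$. It sends $\lambda$ to a $w$-fixed rational cocharacter whose centralizer is $M$. So $w$ lies in the Weyl group of $M$, as required.

*Step 2: Bernstein's argument.* By the Cartan decomposition, every nonzero $ege$ equals $k\,(emae)\,k'$. Here $k,k'\in\mathcal K$, the element $m$ lies in a fixed finite subset of $M(F)$, and $a=b(p)$ for an internal cocharacter $b$ of $A$.

The weights of $A$ on $\mathfrak g$ divide the cocharacters into finitely many closed chambers. Fix one. Choose nonzero generators $b_1,\dots,b_l$ of its monoid, and put $a_i=b_i(p)$ and $T_i=ea_ie$. Split $Q=Q_i^+\oplus Q_i^-$ into the positive and the nonpositive weights of $b_i$. Both summands are Lie subrings, and $J=\exp Q_i^+\cdot\exp Q_i^-$. Thus $e$ factors correspondingly. Since $M$ fixes $\lambda$ and $a_i^{-1}Q_i^-\subset Q$, we get
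$$(em'e)\,T_i=em'a_ie\qquad\text{if }m'\in M(\mathbb F)\text{ and }m'Q_i^+\subset Q.$$

Consequently the $T_i$ commute, and $T_i^j=ea_i^je$. The same identity applies to $m'=m\prod a_j^{k_j}$ once $k_i$ exceeds a standard constant. So each $ege$ is a scalar multiple of an operator $RTR'$, where $R,R'$ come from a finite set and $T$ is a monomial in the $T_i$ of one chamber.

Let $D$ be the internal dimension of $eV$. By Burnside's theorem, the operators $ege$ span $\operatorname{End}(eV)$. By Kazhdan's lemma [B], a commutative algebra of $D\times D$ matrices with $l$ generators has dimension at most $D^{2-\epsilon}$, where $\epsilon=\epsilon(l)>0$. Hence $D^2\le CD^{2-\epsilon}$ with standard $C$ and $\epsilon$. So $D$ is finite.

Supercuspidality makes each $T_i$ internally nilpotent, so $T_i^D=0$. Therefore $emae\neq0$ for only finitely many $a$, all standard. This proves the support assertion. ∎

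## 4. A vanishing criterion

Put $\mathcal X=G(\mathbb F)/H(\mathbb F)$ and $\mathcal A=\{\xi\in\mathfrak g:\xi|_{\mathfrak h}=\nu\}$. For $x=gH(\mathbb F)$, let $H_x,\mathfrak h_x,\nu_x,\mathcal A_x$ be the $g$-conjugates of $H,\mathfrak h,\nu,\mathcal A$.

Let $\bar{\mathfrak h}_x\subset\bar{\mathfrak g}$ be the reduction of $\mathfrak h_x\cap\mathfrak J$. This intersection is a direct summand of $\mathfrak J$, so $\dim\bar{\mathfrak h}_x=\dim H$.

Call $x$ *relevant* if $\mathcal A_x\cap\mathfrak D\ne\emptyset$. The reduction $\bar{\mathcal A}_x$ of this set is then an affine subspace whose direction is the annihilator of $\bar{\mathfrak h}_x$. Since $\nu$ kills commutators, $\bar{\mathfrak h}_x$ is $\beta_\eta$-isotropic for all $\eta\in\bar{\mathcal A}_x$. Equivalently, $\bar{\mathfrak h}_x$ preserves $\bar{\mathcal A}_x$. These constructions are $\mathcal J$-equivariant.

**Lemma 4.1.** *$\bar{\mathfrak h}_x$ is the Lie algebra of a connected algebraic $F$-subgroup $\bar H_x\subset\bar G$.*

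*Proof.* Embed $\bar G$ in $M\times\bar{\mathfrak g}^*$ using the projection to $M$ and the map $\bar g\mapsto\bar g*0$. The coordinates of $\bar g$ are then the standard parts of the coordinates of $(g,\delta(g\lambda-\lambda))$, which are regular functions of $g$.

On $H_x$, any $\dim H+1$ of these functions satisfy a polynomial relation over $\mathbb F$. Scale it to have bounded coefficients and nonzero reduction, and reduce. It follows that the Zariski closure of the image of $H_x(\mathbb F)\cap\mathcal J$ has dimension at most $\dim H$. This group contains $\exp\bar X$ for all small $\bar X\in\bar{\mathfrak h}_x$. ∎

**Lemma 4.2.** *Let $w\in V(n,\Lambda;\eta)$. Let $\ell$ be a linear form with $\ell(w)\neq0$ and $\ell(e^Xw)=\psi(\nu_x(X))\ell(w)$ for all $X\in\mathfrak h_x\cap Q(n,\Lambda)$. Then $x$ is relevant, and $\bar{\mathcal A}_x$ meets $\eta+\mathcal Q(n,\Lambda)^\perp$.*

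*Proof.* The form $\nu_x-(\lambda+\delta^{-1}\eta)|_{\mathfrak h_x}$ is integral on $\mathfrak h_x\cap Q(n,\Lambda)$. So it extends to an element of $Q(n,\Lambda)^\perp$. ∎

**Definition.** A relevant point $x$ is *degenerate* if there is an $F$-cocharacter $b$ of $M$ such that

1. $b$ preserves $\bar{\mathcal A}_x$;
2. $db\notin\bar{\mathfrak h}_x$;
3. $db\in\bar{\mathfrak h}_x+\bar{\mathfrak g}_\eta$ for a Zariski dense set of $\eta\in\bar{\mathcal A}_x$.

**Proposition 4.3.** *Let $x=g_0H(\mathbb F)$ be irrelevant or degenerate. For every $\ell\in\operatorname{Hom}_\Gamma(\pi,\chi)$, the functional $\ell_x=\ell\circ g_0^{-1}$ vanishes on $V_\infty$.*

*Proof.* The irrelevant case follows from Lemmas 2.2 and 4.2. Let $x$ be degenerate, and suppose $\ell_x(w_0)\ne0$ for some $w_0\in V_\infty$.

*Step 1: an unstable vector.* The cocharacter $b$ normalizes $\bar H_x$. The group $N=\bar H_x\,b(\mathbb G_m)$ has an $F$-character $\theta$ with $\ker d\theta=\bar{\mathfrak h}_x$. We can write $\theta=\theta_1/\theta_2$, where $\theta_i$ is the character of an $N$-eigenvector $v_i\neq 0$ in an algebraic representation of $\bar G$. Indeed, $\bar G/N$ has an ample homogeneous line bundle. A high power of it has nonzero sections, and so does the twist of that power by $\theta$.

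By condition 3, for a dense set of $\eta$ there is $Y\in\operatorname{Lie}N\cap\bar{\mathfrak g}_\eta$ with $d\theta(Y)\neq0$. Then $d\theta_i(Y)\ne0$ for some $i$. Differentiating along $Y$ shows that every $\bar G$-invariant polynomial, homogeneous of positive degree in the second variable, vanishes at $(\eta,v_i)$. Since $\bar{\mathcal A}_x$ is irreducible, one of the two vectors has this property for all $\eta\in\bar{\mathcal A}_x$. Call it $v$, and call its representation $W$.

An $M$-invariant polynomial $\phi$ on $\mathfrak m\times W$ extends to the $\bar G$-invariant polynomial $(u*\zeta,v')\mapsto\phi(\zeta,u^{-1}v')$. Hence, for $g\in\mathcal J$,
$$u*\zeta\in\bar{\mathcal A}_{g^{-1}x}\quad\Longrightarrow\quad(\zeta,u^{-1}\bar g^{-1}v)\text{ is unstable}.\tag{4.1}$$

*Step 2: truncation.* Choose $J=\exp Q(n_0,\Lambda_0)$ such that $w_0\in V(n_0,\Lambda_0)$ and $\bar J$ preserves a norm on $W$. For a real number $\epsilon>0$ and $w\in V_\infty$, put
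$$\ell'(w)=\sum_{j\in\mathcal J/J,\ \ \|\bar j^{-1}v\|\ge\epsilon}(w,jw_0)\,\ell_x(jw_0).$$
The sum is finite by Proposition 3.3. By that proposition and Schur orthogonality, the sum over all $j$ is a nonzero constant times $\ell_x(w)$. So we can fix $\epsilon$ with $\ell'(w_0)\ne0$.

The form $\ell'$ has the same equivariance as $\ell_x$ under every $h\in\mathcal J\cap g_0{}^*\Gamma g_0^{-1}$ such that $\bar h$ multiplies $v$ by an element of $\mathbb Z_p^\times$. This includes $h=ge^Xg^{-1}$ for $g\in\mathcal J$ and $X\in\mathfrak h_{g^{-1}x}\cap Q(n,\Lambda)$, because then $\bar h$ lies in a compact subgroup of $\bar H_x(F)$. Thus Lemma 4.2 applies to $\ell'\circ g$ at the point $g^{-1}x$.

Suppose $\ell'(gV(n,\Lambda))\ne0$. By Proposition 3.3, $\bar j^{-1}\bar g$ lies in a fixed compact set for some $j$ occurring in the sum. Hence, for fixed $n$ and $\Lambda$ and any norm on $W$,
$$\inf\{\|\bar g^{-1}v\|:\ g\in\mathcal J,\ \ell'(gV(n,\Lambda))\ne0\}>0.\tag{4.2}$$

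*Step 3: descent.* Take $\Lambda=\Lambda_0$, and take $E$ from Lemma 2.3. Choose $k$ with $p^km\mathcal B\subset\mathcal B$ for all $m\in E$. Put $\Lambda_1=\Lambda\cap\bigcap_{m\in E}m\Lambda$.

There is an $M$-stable decomposition $W=\bigoplus W_i$ with $(u-1)W_i\subset\bigoplus_{j>i}W_j$ for $u\in\mathfrak n$. Compose the norm with the $M$-automorphism that acts by $p^{si}$ on $W_i$. This changes neither the property of $E$ nor the operator norms of its elements. For large $s$ we obtain
$$\|u-1\|\max(1,\|m\|)\le\tfrac12\qquad(u\in\Lambda_1^\vee,\ m\in E).\tag{4.3}$$

Now fix a large $n$. The set in (4.2) is nonempty, since $g=1$ qualifies. Suppose that $\ell'(gV(n,\Lambda))\ne0$, and put $v'=\bar g^{-1}v$.

By (3.4), $\ell'(gw)\neq0$ for some $w\in V(n-k,\Lambda;\zeta_1)$ with $\zeta_1\in p^{-n}\mathcal B$. By Lemma 4.2 and (3.3), $\bar{\mathcal A}_{g^{-1}x}$ contains a point $u*\zeta$ with
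$$u\in\Lambda^\vee,\qquad \zeta\in\zeta_1+p^{k-n}\mathcal B.$$
By (4.1) and Lemma 2.3, some $m\in E$ satisfies $m\zeta\in p^{-n}\mathcal B$ and $\|mu^{-1}v'\|\le\frac12\|u^{-1}v'\|$. By (4.3), $\|mv'\|\le\frac12\|v'\|$.

Our choices give $m\zeta_1\in p^{-n}\mathcal B$ and $m\mathcal Q(n-k,\Lambda)\supset\mathcal Q(n,\Lambda_1)$. Hence $mw\in V(n,\Lambda_1)$. By (3.5), there is $u'\in\Lambda_1^\vee$ such that $g'=gm^{-1}\exp(\delta u')$ satisfies $\ell'(g'V(n,\Lambda))\ne0$. But
$$\|\bar g'^{-1}v\|=\|u'^{-1}mv'\|\le\tfrac12\|\bar g^{-1}v\|.$$
Iterating contradicts (4.2). ∎

**Corollary 4.4.** *Suppose that all but countably many $\mathcal J$-orbits of relevant points contain a degenerate point. Then $\operatorname{Hom}_\Gamma(\pi,\chi)$ is finite-dimensional.*

*Proof.* Fix $V_0=V(n,\Lambda)\ne0$ and $J=\exp Q(n,\Lambda)$. Let $\Sigma$ be the internal set of $g\in G(\mathbb F)$ such that some $\ell\in\operatorname{Hom}_\Gamma(\pi,\chi)$ is nonzero on $g^{-1}V_0$.

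The index $[\mathcal J:J]$ is countable and $[H(F):\Gamma]$ is finite. So by Proposition 4.3, countably many double cosets $Jg\,{}^*\Gamma$ cover $\Sigma$. By saturation, finitely many suffice, say those of $g_1,\dots,g_s$.

A functional $\ell$ vanishing on every $g_i^{-1}V_0$ vanishes on all translates of $V_0$. By irreducibility it is zero. Hence the dimension is at most $s\dim V_0$. ∎

The next lemma supplies the cocharacters.

**Lemma 4.5.** *Let $S\subset M$ be a standard split torus and $y\in\mathcal X$. For all $s\in S(\mathbb F)$ outside finitely many cosets of $S(\mathcal O)$, if $sy$ is relevant then $\bar{\mathcal A}_{sy}$ is preserved by a nontrivial cocharacter of $S$.*

*Proof.* We have $\delta(\mathcal A_{sy}-\lambda)=s\,\delta(\mathcal A_y-\lambda)$. Regard affine subspaces of $\mathfrak g$ as linear subspaces of $\mathfrak g\oplus\mathbb F$. Decompose the Plücker vector of $\delta(\mathcal A_y-\lambda)$ into $S$-weight vectors $w_\gamma$.

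The weights in the Plücker vector of $\bar{\mathcal A}_{sy}$ are those $\gamma$ for which $\gamma(s)w_\gamma$ has minimal $\mathcal O$-valuation. Call this set $I(s)$. There are finitely many possibilities for it.

If the differences of elements of $I(s)$ span $X^*(S)\otimes\mathbb Q$, then $I(s)$ determines $s$ modulo $S(\mathcal O)$, because the value group is torsion-free. Otherwise some nontrivial cocharacter is constant on $I(s)$, and it preserves $\bar{\mathcal A}_{sy}$. ∎

## 5. Proof of Theorem 2.1(a)

Assume that $H$ is spherical, and apply (LS) over $F^a$. Then $[L,L]\subset L_0$. Put $r=\dim L/L_0$. Since $\mathfrak p+\mathfrak h=\mathfrak g$,
$$\dim H=\dim U+\dim L_0,\qquad \dim H+r=\tfrac12(\dim G+\dim L).\tag{5.1}$$
Put
$$\mathfrak a_\nu=\{t\in\mathfrak l:\ t|_{\mathfrak l_0}=\nu|_{\mathfrak l_0}\}\subset\mathfrak z(\mathfrak l).$$
This is an affine space of dimension $r$. Its direction $\mathfrak a_0$ is standard, and $\mathfrak l=\mathfrak l_0\oplus\mathfrak a_0$ orthogonally.

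Suppose a root outside $L$ vanishes on $\mathfrak a_0$. It is then constant on $\mathfrak a_\nu$. The constant depends linearly on $\nu$ and is nonzero for $\nu=\kappa|_{\mathfrak h}$. Using the last part of Lemma 2.2, we modify $\nu$ by a small standard element, avoiding finitely many hyperplanes, so that
$$\text{no root outside }L\text{ is constant on }\mathfrak a_\nu\text{ with infinitesimal value.}\tag{5.2}$$
In particular, the set $\mathfrak a_\nu^{\rm reg}$ of elements with centralizer $L$ is dense in $\mathfrak a_\nu$.

**Lemma 5.1.** *There is a morphism $t\mapsto u_t$ from $\mathfrak a_\nu^{\rm reg}$ to the centralizer of $L_0$ in $U$ such that*
$$H/L_0\times\mathfrak a_\nu^{\rm reg}\to\mathcal A,\qquad(h,t)\mapsto hu_tt$$
*is dominant and generically finite. For every $\xi\in\mathcal A$, the semisimple part of $\xi$ is conjugate into $\mathfrak a_\nu$, and $\dim\mathfrak g_\xi\ge\dim L$. If equality holds, then $[\mathfrak g_\xi,\mathfrak g_\xi]\subset\mathfrak h$.*

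*Proof.* There is a unique $\xi_t$ that agrees with $t$ on $\mathfrak p$ and with $\nu$ on $\mathfrak h$. It lies in $t+\mathfrak u$, so $\xi_t=u_tt$ for a unique $u_t\in U$. By uniqueness, $L_0$ fixes $\xi_t$ and centralizes $u_t$.

The centralizer of $\xi_t$ lies in $P$, so its stabilizer in $H$ is $L_0$. A conjugacy class meets $\mathfrak a_\nu$ in finitely many points. Thus the map has finite fibres, and it is dominant by (5.1).

The remaining assertions hold at the points $h\xi_t$ and follow by continuity. Here we use that the image of $\mathfrak a_\nu$ in $\mathfrak g/\!/G$ is closed. ∎

The key geometric fact is that this structure survives in every limit. Let $c=(c_1,c_2,\dots)$ be generators of $F[\mathfrak m]^M$. Call $\eta\in\bar{\mathcal A}_x$ *regular* if

* $\mu(\eta)$ is semisimple and $\dim\mathfrak m_{\mu(\eta)}=\dim L$;
* the restriction of $c\circ\mu$ to $\bar{\mathcal A}_x$ has rank at least $r$ at $\eta$.

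**Proposition 5.2.** *Let $x$ be relevant. The regular points contain a dense open subset of $\bar{\mathcal A}_x$. At a regular point $\eta$, the space $\bar{\mathfrak h}_x+\bar{\mathfrak g}_\eta$ is maximal isotropic for $\beta_\eta$, and $\dim(\bar{\mathfrak h}_x\cap\bar{\mathfrak g}_\eta)=\dim L_0$.*

*Proof.* The differentials of the invariant functions $c_i\circ\mu$ lie in $\bar{\mathfrak g}_\eta$. At a regular point, $r$ of them are independent modulo $\bar{\mathfrak h}_x$. So the isotropic space $\bar{\mathfrak h}_x+\bar{\mathfrak g}_\eta$ has dimension at least $\dim H+r$. By (5.1) this is the maximum possible, which proves the second assertion. It remains to show that the generic point of $\bar{\mathcal A}_x$ is regular.

*Step 1: the Gauss point.* Choose $\xi_0\in\mathcal A_x\cap\mathfrak D$ and an $\mathcal O$-basis $\eta_1,\dots,\eta_d$ of $\mathfrak h_x^\perp\cap\mathfrak J^\vee$. Let $\mathbb K$ be an algebraic closure of $\mathbb F^a(y_1,\dots,y_d)$. Give it an extension of the Gauss valuation associated with $\mathcal O$, with valuation ring $\mathcal O_{\mathbb K}$ and maximal ideal $\mathfrak o_{\mathbb K}$. Extend $\mathfrak J$, $\mathfrak J^\vee$ and $\mathfrak D$ to $\mathcal O_{\mathbb K}$. The point
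$$\xi=\xi_0+\textstyle\sum y_i\eta_i$$
is generic in $\mathcal A_x$, and $\bar\xi$ is generic in $\bar{\mathcal A}_x$.

The derivations $\partial_i=\partial/\partial y_i$ of $\mathbb K$ satisfy
$$\partial_i\phi\in\phi\,\mathcal O_{\mathbb K}\qquad(\phi\in\mathbb K).\tag{5.3}$$
Indeed, they preserve the Gauss valuation ring. That ring has divisible value group and residue characteristic zero. By Ostrowski's theorem, its strict henselization is therefore $\mathcal O_{\mathbb K}$. Derivations extend along étale maps, so $\partial_i$ preserves $\mathcal O_{\mathbb K}$. Finally, every $\phi\ne0$ is a constant times a unit.

*Step 2: eigenvalues.* In the definition of $\Psi$, replace $\exp(\delta u)$ by an ordered product $\prod_\alpha\exp(u_\alpha\delta e_\alpha)$ over root vectors $e_\alpha\in\mathfrak n$. The resulting map is polynomial with integral coefficients, and it has the same reduction $u*\zeta$. By Hensel's lemma over $\mathcal O_{\mathbb K}$, the point $\xi$ is conjugate to $\lambda+\zeta$, where $\zeta\in\mathfrak m(\mathcal O_{\mathbb K})$ has residue $\bar\zeta=\mu(\bar\xi)$.

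Since $\operatorname{ad}(\lambda+\zeta)$ is invertible on $\mathfrak n$, Lemma 5.1 shows that $\zeta$ is semisimple and $\dim\mathfrak m_\zeta=\dim L$. It is $M(\mathbb K)$-conjugate to a point $\tau$ of a standard Cartan subalgebra $\mathfrak t\subset\mathfrak m$. This point is integral, because $c(\tau)$ is.

Write $x=g_0H(\mathbb F)$. By Lemma 5.1, $\xi=\gamma t$ with $\gamma=g_0hu_t$ and $t\in\mathfrak a_\nu^{\rm reg}(\mathbb K)$. Then $t=w(\lambda+\tau)$ for some $w\in G(F^a)$ that carries $\mathfrak t$ to a Cartan subalgebra of $\mathfrak l$. In particular, $\partial_it=w\,\partial_i\tau$ lies in $\mathfrak a_0(\mathcal O_{\mathbb K})$.

*Step 3: the residues of the $\partial_it$ span $\mathfrak a_0$.* Suppose not. Then some $z\in\mathfrak a_0(\mathcal O_{\mathbb K})$ with nonzero residue satisfies $\langle z,\partial_it\rangle\in\mathfrak o_{\mathbb K}$ for all $i$. Differentiating $\xi=\gamma t$ and using $[\gamma z,\xi]=0$ gives
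$$\langle\gamma z,\eta_i\rangle=\langle z,\partial_it\rangle\in\mathfrak o_{\mathbb K}.$$
Hence $\gamma z=Y+Z$ with $Y\in\mathfrak h_x(\mathbb K)$ and $Z\in\mathfrak o_{\mathbb K}\mathfrak J$. Since $[Y,\xi]=-[Z,\xi]$, we have $[Y,\xi]=\sum e_i\eta_i$ with all $e_i\in\mathfrak o_{\mathbb K}$.

Choose a character $\theta$ of the torus $L/L_0$ such that $d\theta(z)$ is a unit. Choose an $L$-eigenvector $v_0$ of weight $\theta$ in a representation of $G$, for example an extremal weight vector. Put $v=\gamma v_0$.

As a function of $(hL_0,t)$, the vector $v$ is $H_x$-equivariant. The vector fields of $\mathfrak h_x$ on this generically finite cover of $\mathcal A_x$ are the unique lifts of those on $\mathcal A_x$. By $\mathbb K$-linearity, $Yv=\sum e_i\partial_iv$. Therefore
$$d\theta(z)\,v=(\gamma z)v=\textstyle\sum e_i\partial_iv+Zv.$$
Consider sup norms for the valuation of $\mathbb K$. The left side has the same norm as $v$. By (5.3) and $\mathfrak J\subset\mathfrak g(\mathcal O_{\mathbb K})$, the right side has strictly smaller norm. This contradiction proves the claim.

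*Step 4: conclusion.* By (5.3), the $\partial_i$ induce derivations of the residue field. By Step 3, the vectors $\partial_i\bar\tau$ span $w^{-1}\mathfrak a_0$. So $\bar\tau$ has transcendence degree at least $r$ over $F^a$, and so does $c(\bar\tau)=c(\mu(\bar\xi))$. This is the rank condition.

Suppose a root $\alpha$ of $M$ vanishes on $\bar\tau$. Differentiating shows that $w\alpha$ vanishes on $\mathfrak a_0$. Its constant value on $\mathfrak a_\nu$ is $\alpha(\tau)$, which is infinitesimal. By (5.2), $w\alpha$ is a root of $L$. The semisimple part $\bar\zeta_s$ is conjugate to $\bar\tau$, so
$$\dim\mathfrak m_{\bar\zeta_s}\le\dim L=\dim\mathfrak m_\zeta\le\dim\mathfrak m_{\bar\zeta}.$$
Thus $\mathfrak m_{\bar\zeta}=\mathfrak m_{\bar\zeta_s}$. This forces $\bar\zeta$ to be semisimple, with centralizer of dimension $\dim L$. ∎

**Proposition 5.3.** *All but countably many $\mathcal J$-orbits of relevant points contain a degenerate point.*

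*Proof.* *Step 1: a countable set of covectors.* Fix representatives $L'$ of the finitely many $M(F)$-conjugacy classes of twisted Levi subgroups of $M$. Let $Z_{L'}$ be the set of $\zeta\in\mathfrak z(\mathfrak l')(\mathbb F^a)$ such that $\lambda+\zeta$ is $G$-conjugate into $\mathfrak a_\nu$. It is a variety of dimension at most $r$.

Let $c_I$ denote an $r$-tuple of the $c_i$. There is a nonzero polynomial $\Delta$ over $\mathbb F^a$ such that all the maps $c_I:Z_{L'}\to\mathbb A^r$ have finite fibres over $\{\Delta\ne0\}$. Let $\mathcal C$ consist of the elements $\lambda+\zeta$ with $\zeta$ in such a fibre over a point of $\mathbb Q^r$. The set $\mathcal C$ is countable.

Let $x$ be relevant. By Proposition 5.2, some $c_I\circ\mu$ is submersive on a nonempty open set of regular points of $\bar{\mathcal A}_x(F)$. Its image is open in $F^r$, so it contains some $a\in\mathbb Q^r$ with $\Delta(a)\ne0$. Apply (H) to the equations
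$$\Psi(u,\zeta)\in\delta(\mathcal A_x-\lambda),\qquad c_I(\zeta)=a.$$
After translating $x$ by $\mathcal J$, we obtain $\xi=\lambda+\zeta\in\mathcal A_x$ with $\zeta\in\mathfrak m(\mathcal O)$, $c_I(\zeta)=a$ and $\bar\xi$ regular.

Translating by $M(F)$, we may assume that the centralizer of $\bar\xi$ is one of the groups $L'$. The map $M\times\mathfrak l'\to\mathfrak m$ is submersive at $(1,\bar\xi)$. So after translating by an element of $M$ infinitesimally close to $1$, we have $\zeta\in\mathfrak l'(\mathcal O)$. Now $\operatorname{ad}\xi$ is invertible on $\mathfrak l'^\perp$, and Lemma 5.1 gives $\mathfrak g_\xi=\mathfrak l'$. Hence $\xi\in\mathcal C$.

It therefore suffices to fix $\xi\in\mathcal C$ and $L'$, and to treat the points $x$ such that $\xi\in\mathcal A_x$, $\bar\xi$ is regular in $\bar{\mathcal A}_x$, and $\mathfrak g_\xi=\bar{\mathfrak g}_{\bar\xi}=\mathfrak l'$.

*Step 2: finitely many torus orbits.* For such an $x$,
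$$\dim(\mathfrak h_x\cap\mathfrak l')\le\dim(\bar{\mathfrak h}_x\cap\mathfrak l')=\dim L_0.\tag{5.4}$$
The space $\mathfrak h_x+\mathfrak l'$ is isotropic for $\langle\xi,[\cdot,\cdot]\rangle$. By (5.1) and (5.4) it is maximal isotropic, and equality holds in (5.4).

Consider the variety $\{y\in G/H:\xi\in\mathcal A_y\}$. Its tangent space at $x$ lies in
$$\{Y:[Y,\xi]\in\mathfrak h_x^\perp\}/\mathfrak h_x=(\mathfrak h_x+\mathfrak l')/\mathfrak h_x.$$
So the geometric orbit $L'x$ is open in this variety. There are finitely many open orbits. Fix one.

By Lemma 5.1 its stabilizer $L_1$ contains $[L',L']$. So $L_1$ is cut out by a Galois-stable group of characters of $L'$. Since $F$ is algebraically closed in $\mathbb F$, the group $L_1$ is standard. The $\mathbb F$-points of the orbit form a torsor under $T(\mathbb F)$, where $T=L'/L_1$ is a standard torus.

Choose a split torus $S\subset Z(L')$ that maps isogenously onto the maximal split subtorus of $T$. Let $\Omega\subset L'(F)$ be a compact open subgroup. The image of $\Omega S(F)$ has finite index in $T(F)$. The group ${}^*\Omega\subset\mathcal J$ fixes $\xi$. So after translating by it, we have $x=sy$ with $s\in S(\mathbb F)$ and $y$ in a fixed finite set.

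*Step 3: degeneracy.* By Lemma 4.5, outside finitely many $\mathcal J$-orbits there is a nontrivial cocharacter $b$ of $S$ preserving $\bar{\mathcal A}_x$. Equality in (5.4) gives $\bar{\mathfrak h}_x\cap\mathfrak l'=\mathfrak l_1$, so $db\notin\bar{\mathfrak h}_x$.

Since $b$ preserves $\bar{\mathcal A}_x$, the vector $db$ is $\beta_\eta$-orthogonal to $\bar{\mathfrak h}_x$ for every $\eta\in\bar{\mathcal A}_x$. At regular $\eta$, maximal isotropy gives $db\in\bar{\mathfrak h}_x+\bar{\mathfrak g}_\eta$. So $x$ is degenerate. ∎

Proposition 5.3 and Corollary 4.4 prove Theorem 2.1(a), and hence **Theorem A**. ∎

## 6. Proof of Theorem B

### Sufficiency

We prove Theorem 2.1(b). Now $\pi$ and $\nu$ are standard, $M=G$, $\lambda=0$ and $\mathcal J=G(\mathcal O)$.

Apply (LS) over $F$. The open $P$-orbit in $G/H$ is $U\times Y$, where $Y=L/L_0$. The action of $L$ on $Y$ factors through a group that is anisotropic modulo its centre. All $F$-subgroups of that group are reductive, so $Y$ is affine. Also, $L(F)$ has finitely many orbits on $Y(F)$. So there is a split torus $S\subset Z(L)$ with $S\cap L_0$ finite and $Y(F)/S(F)$ compact.

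Define $\mathfrak a_\nu\subset\mathfrak l$ by the formula of §5. After adding a small multiple of $\kappa|_{\mathfrak h}$ to $\nu$, we may assume that some element of $\mathfrak a_\nu$ acts invertibly on $\mathfrak g/\mathfrak p$.

*Step 1: normal form.* This is a version of the weak polar decomposition of [KK]. Let $\phi\ne0$ be a rational function on $G_{\mathbb F}$. Scale its numerator and denominator to have bounded coefficients and nonzero reduction. This shows that $d\phi/\phi$ is defined and bounded at Zariski-general points of $G(F)$.

Choose generators of $F[U\times Y]$ consisting of coordinates on $U$ and $S$-eigenfunctions on $Y$. Given $x\in\mathcal X$, translate it by a general element of $G(F)$. Then $x=(u,y')\in U\times Y$. Moreover, the logarithmic derivatives at $x$ of these generators and of $f$ are bounded on $\mathfrak g(\mathcal O)$.

The logarithmic derivative of $f$ is $u\kappa$. Since $u\mapsto u\kappa$ is a closed embedding, $u\in U(\mathcal O)$. Write $y'=lsy$ with $l\in L(\mathcal O)$, $s\in S(\mathbb F)$, and $y$ in a fixed finite subset of $Y(F)$.

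The $P$-equivariant map $(u_1,y_1)\mapsto(u_1,s^{-1}y_1)$ sends $x$ to a bounded point. Its derivative at $x$ is therefore bounded on $\mathfrak g(\mathcal O)$. This remains true after translating $x$ by $(ul)^{-1}$, so assume $x=sy$.

The standard part of this derivative kills $\bar{\mathfrak h}_x$. On $\mathfrak p$ it is the derivative of the orbit map at $y$, whose kernel is the stabilizer algebra $\mathfrak l_y$. Counting dimensions,
$$\bar{\mathfrak h}_x\cap\mathfrak p=\mathfrak l_y,\qquad\bar{\mathfrak h}_x+\mathfrak p=\mathfrak g.\tag{6.1}$$

*Step 2: degeneracy.* Let $x=sy$ be relevant. By Lemma 4.5, outside finitely many $\mathcal J$-orbits, a nontrivial cocharacter $b$ of $S$ preserves $\bar{\mathcal A}_x$. By (6.1), $db\notin\bar{\mathfrak h}_x$.

Also by (6.1), the projection $\mathfrak p\to\mathfrak l$ identifies $\bar{\mathcal A}_x\cap\mathfrak p$ with $\{t\in\mathfrak l:t=\nu_y\text{ on }\mathfrak l_y\}$. This set is an $L(F^a)$-conjugate of $\mathfrak a_\nu$. Since $b$ is central in $L$, it fixes $\bar{\mathcal A}_x\cap\mathfrak p$ pointwise.

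Some $\eta\in\bar{\mathcal A}_x\cap\mathfrak p$ acts invertibly on $\mathfrak g/\mathfrak p$. Then $[\bar{\mathfrak h}_x,\eta]$ surjects onto $\mathfrak g/\mathfrak p$. So the action map $\bar H_x\times(\bar{\mathcal A}_x\cap\mathfrak p)\to\bar{\mathcal A}_x$ is submersive at $(1,\eta)$, hence dominant. A point $h\eta'$ of its image is annihilated by $h\,db\in db+\bar{\mathfrak h}_x$. Thus $x$ is degenerate, and Corollary 4.4 applies.

### Necessity

Return to the setting of §1, and suppose that $H$ has no open orbit on $G/P_0$. By Rosenlicht's theorem, there is a nonconstant $H$-invariant rational function on $G/P_0$, defined over $F$. So $(G/P_0)(F)$ contains infinitely many disjoint nonempty $H(F)$-stable open sets.

Integration over these sets gives infinitely many independent invariant functionals on the representation of smooth measures on $(G/P_0)(F)$. This representation has finite length. So one of its irreducible subquotients $\pi$ has $m(\pi,1)=\infty$. ∎

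## 7. Proof of Theorem C

Let $\mathcal H$ be the Hecke algebra of $G(F)$. The distributions in question are the functionals on $\mathcal H/\mathfrak q\mathcal H$ that are equivariant for a character of $H_1(F)\times H_2(F)$. Here $\mathfrak q$ is the kernel of a character of the Bernstein centre. The subgroup $H_1\times H_2\subset G\times G$ is spherical. By Theorem A, it suffices to bound the length of $\mathcal H/\mathfrak q\mathcal H$ as a representation of $G(F)\times G(F)$, that is, as a bimodule.

We use Bernstein's description of the blocks [R, Chapter VI]. If the quotient is nonzero, it belongs to one block, given by a Levi subgroup $L$ and a supercuspidal representation $\sigma$. Let $L^1\subset L(F)$ be the subgroup generated by the compact subgroups, and put $R=\mathbb C[L(F)/L^1]$. Then $\Pi=\operatorname{Ind}_P^G(\sigma\otimes R)$ is a finitely generated projective generator of the block. The centre of the block is $R^\Theta$, acting on $\Pi$ through $R$. Here $\Theta$ is a finite group of order at most $|W_G|\,[L(F):Z(L)(F)L^1]$, where $W_G$ is the Weyl group. So $|\Theta|$ is bounded in terms of $G$.

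The algebra $R$ has at most $2\operatorname{rk}G$ generators, each satisfying a monic equation of degree $|\Theta|$ over $R^\Theta$. Hence $\dim R/\mathfrak qR\le|\Theta|^{2\operatorname{rk}G}$. A representation induced from an irreducible supercuspidal has length at most $|W_G|$. So $\Pi/\mathfrak q\Pi$ has length at most
$$N=|W_G|\,|\Theta|^{2\operatorname{rk}G}.$$

The algebra $\mathcal H/\mathfrak q\mathcal H$ is Morita equivalent to $\operatorname{End}(\Pi/\mathfrak q\Pi)^{\rm op}$, which has dimension at most $N^2$. Morita equivalence preserves the lattice of two-sided ideals. So the bimodule length of $\mathcal H/\mathfrak q\mathcal H$ is at most $N^2$. ∎
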